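# Quasi-isometric rigidity of Dehn fillings in dimensions four and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify up to quasi-isometry the groups obtained by $2\pi$-filling the cusps of a finite volume hyperbolic manifold or orbifold of dimension at least 4. The filling tori may have any dimensions. Every quasi-isometry between two such groups lifts to the original lattices, and is therefore induced by an isometry of the hyperbolic space. In particular, these groups are quasi-isometrically rigid. The same holds for the nonpositively curved toroidal compactifications of complex hyperbolic manifolds constructed by Hummel and Schroeder.

## Introduction

Almost all closed Dehn fillings of a cusped hyperbolic 3-manifold are hyperbolic, so their fundamental groups are quasi-isometric to one another. In higher dimensions there are several ways to fill a cusp. Schroeder [Sc] collapsed circles in the cusp tori and obtained nonpositively curved manifolds. Mosher and Sageev [MS] collapsed the whole tori and obtained hyperbolic groups. Fujiwara and Manning [FM] allowed subtori of any dimension, and showed that the fillings of one manifold give infinitely many non-isomorphic groups. The quasi-isometry classification of these groups has, to our knowledge, remained open. This paper provides it.

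By a *filling* we mean a quotient $G=\Gamma/N$ of a non-uniform lattice $\Gamma<\mathrm{Isom}(\mathbb H)$, of one of the following two kinds.

**(R)** $\mathbb H$ is a real hyperbolic space of dimension at least 4, with a $\Gamma$-invariant family of disjoint closed horoballs $b$, one at each parabolic point. The normal subgroup $N$ is torsion-free and is generated by the groups $N_b=N\cap\mathrm{Stab}(b)$. Each $N_b$ is a nontrivial group of translations of the horosphere $\partial b$, whose nontrivial elements have length greater than $2\pi$.

**(C)** $\mathbb H$ is a complex hyperbolic space of complex dimension at least 2, and $\mathbb H/\Gamma$ is a manifold with a smooth toroidal compactification $\overline M$. The manifold $\overline M$ has a Riemannian metric for which the added tori are flat and totally geodesic, and whose curvature is negative away from them. The group $N$ is the kernel of $\Gamma\to\pi_1\overline M$.

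Class (R) contains the fundamental groups of all the $2\pi$-fillings of [Sc], [MS] and [FM] in these dimensions. It also contains all sufficiently deep group theoretic Dehn fillings of $\Gamma$ in which every cusp is filled (see Section 5). Metrics as in (C) were constructed by Hummel and Schroeder. They exist after passing to a suitable finite index subgroup of any given non-uniform lattice ([HS], [Hu]).

**Theorem 1.** *Every quasi-isometry between fillings $\Gamma/N$ and $\Gamma'/N'$ is, up to bounded distance, induced by an isometry $h:\mathbb H\to\mathbb H'$ with $hNh^{-1}=N'$. The following are equivalent:*

1. *the two fillings are quasi-isometric;*
2. *$N$ and $N'$ are conjugate by an isometry;*
3. *the two fillings have isomorphic subgroups of finite index.*

Here "induced" means that the quasi-isometry agrees, on an orbit of $\Gamma/N$, with the isometry $\mathbb H/N\to\mathbb H'/N'$ given by $h$.

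**Theorem 2.** *Let $G=\Gamma/N$ be a filling, and let $\Lambda$ be the normalizer of $N$ in $\mathrm{Isom}(\mathbb H)$.*

1. *$G$ has finite index in $\Lambda/N$, and $\Lambda/N$ is the quasi-isometry group of $G$.*
2. *Every finitely generated group quasi-isometric to $G$ admits a homomorphism to $\Lambda/N$ with finite kernel and finite index image.*

Świątkowski [Sw] showed that all Mosher–Sageev groups of dimension $n+1$ have the same Gromov boundary, the tree of tori $\mathcal X(T^n)$. Their geometry, by contrast, nearly determines the filling.

**Theorem 3.** *A quasi-isometry class contains only finitely many fillings of a given lattice. For each $n\ge3$ the Mosher–Sageev groups with boundary $\mathcal X(T^n)$ form infinitely many quasi-isometry classes.*

Infinitely many quasi-isometry classes with a common boundary have been found by means of conformal dimension, for the Pontryagin sphere in [CDSS] and for trees of 3-manifolds in [Ma]. That method does not give rigidity. The strategy of lifting a map from a filling to the original group appears in [DG], for isomorphisms along sequences of deeper and deeper fillings, and in [MaS], for quotients of mapping class groups.

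Our results follow from Main Theorem, stated in Section 1, which lifts quasi-isometries from $G$ to $\Gamma$, combined with the rigidity theorem of Schwartz [Sch]. The group $G$ acts on a $CAT(0)$ space $X$, and $N$ is the fundamental group of the complement of the filling cores in $X$. A quasi-isometry destroys this complement, but it respects loops that lie far from a given finite set of cores. We push loops out, apply the quasi-isometry, and push them back in. The new point is that the result stabilizes as more cores are taken into account (Proposition 3.2).

Our deformations belong to the Morse theory of distance functions, used to study boundaries in [DJ], [FM] and [Sw]. They are constructed in Section 2. Main Theorem is proved in Sections 3 and 4, and Theorems 1–3 in Section 5.

## 1. Cored spaces and Main Theorem.

We write $B(E,R)$ for the open $R$-neighbourhood of a point or set $E$. A *$\mu$-quasi-geodesic* is a $(\mu,\mu)$-quasi-isometric embedding of an interval of reals or integers. Our reference for $CAT(0)$ spaces is [BH].

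**Definition 1.1.** Let $X$ be a proper $CAT(0)$ space and $G$ a discrete cocompact group of its isometries. Suppose we are given a nonempty, locally finite, $G$-invariant family of pairwise disjoint closed convex subsets, called *cores*. Denote their union by $\Sigma$, and put $U^\circ=U\setminus\Sigma$ for $U\subset X$. We call $X$ a *cored space* if:

1. $X^\circ$ is a connected Riemannian manifold of dimension $d\ge4$ and of negative sectional curvature, whose metric agrees locally with that of $X$;
2. each core is isometric to a Euclidean space, possibly a point, and a geodesic segment with two distinct points in a core is contained in it;
3. the cores $c$ have pairwise disjoint open neighbourhoods homeomorphic to $c\times\mathrm{Cone}(T_c)$, with $c$ corresponding to $c\times\{\text{vertex}\}$, where the *linking torus* $T_c$ has dimension $d-1-\dim c\ge1$;
4. if $N=\pi_1X^\circ$ and $\Gamma$ is the group of all lifts of elements of $G$ to the universal cover of $X^\circ$, then some finite subset of $N$ has trivial centralizer in $\Gamma$.

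Thus $G=\Gamma/N$, and $\Gamma$ acts on $X$ through $G$. The group $\Gamma$ is finitely generated in our applications, and we assume this throughout. We fix a base point $o\in X$. Primes refer to a second cored space.

**Main Theorem.** *For every quasi-isometry $\varphi:X\to X'$ of cored spaces there are an isomorphism $\psi:N\to N'$ and a quasi-isometry $\Phi:\Gamma\to\Gamma'$ such that $\Phi(n\gamma)=\psi(n)\Phi(\gamma)$ for all $n\in N$, $\gamma\in\Gamma$, and such that the distances $d(\Phi(\gamma)o',\varphi(\gamma o))$ are bounded.*

In the rest of this section we record the basic geometry of a cored space. By cocompactness and local finiteness, we may rescale so that *distinct cores are at distance greater than 20*.

**Lemma 1.2.** *Let $D\subset X$ be closed and convex, and suppose that $d(\cdot,D)$ is a positive constant on a nondegenerate geodesic segment $\sigma$. Then $\sigma$ and the shortest segments from its endpoints to $D$ lie in a single core.*

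**Proof:** The endpoints of $\sigma$ and their projections to $D$ form a quadrilateral with all angles at least $\pi/2$. It spans a flat rectangle ([BH], II.2.11). This rectangle misses the negatively curved manifold $X^\circ$, so it lies in one core. ∎

It follows that the cores are *isolated*: for each $R$ the sets $B(c,R)\cap B(c_1,R)$, $c\ne c_1$, have uniformly bounded diameter. Otherwise, translating the midpoints of longer and longer segments into a compact set, we would find a line in one core at bounded, hence constant, distance from another core. This contradicts Lemma 1.2.

Call a core *large* if its dimension is at least 2. Every flat of dimension at least 2 lies in a large core, so $X$ has isolated flats and is hyperbolic relative to the large cores ([HK], Theorems 1.2.1 and 1.2.3). We use three standard consequences (see Section 4 of [HK], and [DS]).

**(F1)** For each $L$ and $k\ge 2$ there is $R$ such that every $(L,L)$-quasi-isometric embedding $\mathbb R^k\to X$ has image in $B(c,R)$ for some large core $c$.

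**(F2)** (Relative fellow travelling.) For each $\mu$ there is $M$ with the following property. Let $\alpha$ be a $\mu$-quasi-geodesic and $\sigma$ the geodesic with the same endpoints. Then each point of $\sigma$ is either $M$-close to $\alpha$, or lies on a subsegment of $\sigma$ which is contained in $B(c,M)$ for a large core $c$ and whose two endpoints are $M$-close to $\alpha$.

**(F3)** (Relatively thin triangles.) There is $\delta$ such that for every geodesic triangle there is a set $c$, empty or a large core, for which each side lies in the $\delta$-neighbourhood of the union of $c$ and the other two sides.

## 2. Pushing outwards and inwards.

A *centre* is a point of $X$ or a core. For a centre $E$ put $f_E=d(\cdot,E)$. For each core $c\ne E$ fix a shortest segment $s_c$ from $E$ to $c$, and let $p_c\in c$ be its endpoint. The nearest point projection to $s_c$ sends all of $c$ to $p_c$. Hence it sends $B(c,3)$ into $B(p_c,3)$.

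We also fix a continuous function $\chi:[0,\infty)\to[0,1]$ equal to 1 on $[0,2]$ and to 0 on $[3,\infty)$.

**Lemma 2.1.** *There is $\eta\in(0,1/2]$, independent of $E$ and $c$, with the following property. Let $q\in s_c\cap B(p_c,3)$, and let $\sigma$ be a geodesic of length at least 1 which starts at $q$ and projects to $q$ on $s_c$. Then $f_E\circ\sigma$ is nondecreasing, and it grows by at least $\eta$ on each interval of length 1.*

**Proof:** Write $f=f_E$. If $q\notin E$, the angle at $q$ between $\sigma$ and the direction towards $E$ is at least $\pi/2$. Hence, in all cases, the convex function $f\circ\sigma$ is nondecreasing. It remains to bound $f(\sigma(1))-f(q)$ from below.

If $f(q)\le1$, then $E$ is a point, and $f(\sigma(1))\ge\sqrt{f(q)^2+1}\ge f(q)+\sqrt2-1$.

Otherwise let $D=\{f\le f(q)-1\}$, and let $q^-\in s_c$ be the projection of $q$ to $D$. Suppose there is a sequence of such configurations with $f(\sigma(1))-f(q)\to0$. Translate $q$ into a compact set, and pass to a subsequence along which $c$ is constant and $\sigma|_{[0,1]}$, $q^-$ and $D$ converge. In the limit $d(\cdot,D)=1$ on $\sigma$, so $[q,q^-]$ lies in a core by Lemma 1.2. But along $[q,q^-]$ the distance to $c$ is strictly increasing and at most 4, which is a contradiction. ∎

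**Lemma 2.2.** *There is $\lambda$ with the following property. For every centre $E$, every finite complex $P$ of dimension at most 2 and every map $u:P\to X^\circ$, there is a homotopy $u_t:P\to X^\circ$, $t\ge0$, with $u_0=u$, all of whose tracks $\alpha(t)=u_t(z)$ satisfy*
$$d(\alpha(s),\alpha(t))\le\lambda(t-s)+\lambda,\qquad f_E(\alpha(t))-f_E(\alpha(s))\ge (t-s)/\lambda-\lambda\qquad(s\le t).$$

We say that a path with these two properties *escapes from $E$*. Such a path is a $\lambda$-quasi-geodesic.

**Proof:** We use two moves.

*Move (a).* Push $y\in X^\circ\setminus E$ along the continuation of the shortest segment from $E$ to $y$, by the distance $\frac12\min\{1,\rho(y)\}$. Here $\rho(y)$ is the distance from $y$ to the union of the cores other than $E$. The continuation is a Riemannian geodesic in $X^\circ$ and depends continuously on $y$. The function $f_E$ grows along it with unit speed.

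*Move (b).* For a core $c\ne E$ and $y\in B(c,3)\setminus(c\cup s_c)$, let $q$ be the projection of $y$ to $s_c$. Push $y$ along the continuation of $[q,y]$ by the distance $\chi(d(y,c))$.

This continuation never meets $c$. Indeed, all its points project to $q$. If it met $c$, we would have $q=p_c$, and then $y\in c$ by convexity. So the move takes place in $X^\circ$ and is continuous. By Lemma 2.1 it does not decrease $f_E$, and it increases $f_E$ by at least $\eta$ when $d(y,c)\le2$.

The moves are undefined only on a locally finite family of smooth arcs in $X^\circ$, and at $E$ if this is a point. Since $\dim P+1<d$, a map of $P$ can be pushed off this set by a homotopy in $X^\circ$ of size less than $\eta/8$.

Consider the cycle consisting of such a perturbation, move (a), another perturbation, and move (b). It moves each point by at most 2. It increases $f_E$ by at least $\eta/2$: the gain comes from (a) if $\rho(y)\ge1$, and from (b) otherwise. Repeating the cycle once per unit of time proves the lemma. ∎

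Given $R$, we may stop the track of $z$ at the time $\lambda\max\{0,R+\lambda-f_E(u(z))\}$. The resulting map misses $B(E,R)$. Points outside $B(E,R+\lambda)$ do not move, and no point moves farther than $R^+=\lambda^2(R+\lambda)+\lambda$.

For a finite set $\mathcal E$ of cores put
$$A(\mathcal E,R)=B(o,R)\cup\bigcup_{c\in\mathcal E}B(c,R).$$
A subset of $X$ is *small* if it lies in some $A(\mathcal E,R)$. A family $F$ of cores is *small* if its union is small. We write $X_F=X\setminus\bigcup F$.

**Lemma 2.3.** *For any $\mathcal E$ and $R$ there is $R'\ge R$ with the following property. Every map $u:P\to X^\circ$ of a finite complex of dimension at most 2 is homotopic in $X^\circ$ to a map missing $A(\mathcal E,R)$, by a homotopy which does not move the points mapped outside $A(\mathcal E,R')$. If $u$ misses $B(o,R')$, then no point moves farther than $R^+$.*

**Proof:** Choose $T\ge R+R^+$ so that the sets $B(c,R+\lambda+R^+)$, $c\in\mathcal E$, are pairwise disjoint outside $B(o,T)$. Put $R'=T+\lambda$. Push $u$ out of $B(o,T)$, and then out of each $B(c,R)$ in turn. By the choice of $T$, each point is moved by at most one of the latter pushes, and it ends outside $A(\mathcal E,R)$. ∎

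We now push in the opposite direction. We enlarge $\lambda$, if necessary, so that it also serves in the next lemma.

**Lemma 2.4.** *Let $B=B(x,r)$ be a ball with $r\ge1$, and let $F$ be a finite family of cores at distance at most $r$ from $x$.*

1. *If all cores of $F$ meet $B$, then $B\cap X_F\to X_F$ is a weak homotopy equivalence.*
2. *Let $c_*\notin F$ be a core at distance exactly $r$ from $x$, with nearest point $p_*$. Let $v,w$ be maps of a finite graph into $X_{F\cup\{c_*\}}$ which are homotopic in $X_F$, and let the image of $w$ lie in $B$. Suppose that no point in the image of $v$ is joined to $p_*$ by a $\lambda$-quasi-geodesic outside $B$. Then $v$ and $w$ are homotopic in $X_{F\cup\{c_*\}}$.*

**Proof:** Put $f=d(x,\cdot)$ and $D=6+6/\eta$, and let $p_c$ be the point of $c$ nearest to $x$. By Lemma 2.1 and convexity, $f(z)-f(p_c)\ge\eta\, d(z,p_c)$ for $z\in c$ with $d(z,p_c)\ge1$. Hence
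$$f(y)-f(p_c)\ge\tfrac\eta2\,d(y,p_c)\quad\text{if } y\in B(c,3)\text{ and }d(y,p_c)\ge D.\tag{$*$}$$
Fix $0<\tau<1/(2D)$, and consider the following cycle of two moves.

(a) Push $y$ towards $x$ by $\frac12\min\{1,f(y),d(y,\bigcup F)\}$.

(b) If $y\in B(c,3)$ with $c\in F$, push $y$ towards $p_c$ by $\chi(d(y,c))\min\{D,(1-\tau)d(y,p_c)\}$.

The cycle is a homotopy of the identity of $X_F$; for (b) this follows from Definition 1.1(2). It moves points by at most $D+1$. By convexity, $B$ stays in $B$, and $f$ does not increase outside $B$. A point of $B(p_c,\tau D)$, $c\in F$, stays in $B(p_c,1)$ and ends in $B(p_c,\tau D)$.

Put $U=B\cup\bigcup_{c\in F}B(p_c,\tau D)$. We claim that the cycle either takes a point $y\notin U$ into $U$, or lowers $f(y)$ by at least $\eta/2$. If $d(y,\bigcup F)\ge1$, then (a) lowers $f$ by $1/2$. Otherwise, after (a) the point lies in $B(c,2)$ for some $c\in F$. If it is then at distance at least $D$ from $p_c$, we apply $(*)$. If not, (b) takes it into $B(p_c,\tau D)$.

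Thus finitely many cycles carry any compact set into $U$. Under the assumption of (1) we have $U=B$ for small $\tau$, and (1) follows.

To prove (2), first apply to $v$ the cycles for the family $F\cup\{c_*\}$. Follow a point until it first lies in $U\cup B(p_*,\tau D)$. If it were then outside $U$, its successive positions followed by $p_*$ would form a $\lambda$-quasi-geodesic outside $B$, with $\lambda$ depending only on $\eta$. This is excluded. So $v$ is homotopic in $X_{F\cup\{c_*\}}$ to a map $v_1$ into $U$.

Now take a homotopy from $v_1$ to $w$ in $X_F$, and apply to it the cycles for $F$ until it lies in $U$. Its two ends move inside $B\cup\bigcup_{c\in F}B(p_c,1)$. This set contains $U$ and misses $c_*$, which proves (2). ∎

## 3. Proof of Main Theorem.

By an *$L$-quasi-isometry* we mean an $(L,L)$-quasi-isometry $\varphi:X\to X'$ together with an $(L,L)$-quasi-isometry $\bar\varphi:X'\to X$, such that both compositions are $L$-close to the identity and both maps are uniformly continuous. Any quasi-isometry is at bounded distance from such a map, with constants depending only on the original ones. To see this, map $X$ to the nerve of a locally finite invariant cover by balls, and extend from the vertices by geodesic coning.

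**Lemma 3.1.** *For each $L$ there is $R$ such that for every $L$-quasi-isometry and every core $c'$ of $X'$ of positive dimension, $\bar\varphi(c')\subset B(c,R)$ for some core $c$ of $X$. In particular, preimages of small sets under $\varphi$ are small.*

**Proof:** For large cores this is (F1). For lines we use compactly supported cohomology with coefficients in $\mathbb Z/2$.

Let $U$ be $X$ or an open ball of radius at least 1. Poincaré duality, Lemma 2.4(1) and excision give
$$H^j_c(U^\circ)\cong H_{d-j}(U^\circ)\cong\bigoplus_{c\cap U\neq\emptyset}H_{d-j}(T_c)\qquad(j<d).$$
If a core $c$ of dimension $k$ meets $U$, then $H^*_c(c\cap U)$ is $\mathbb Z/2$, in degree $k$. By the local model in Definition 1.1(3), the connecting homomorphism of the pair $(U,U\cap\Sigma)$ takes its generator to the fundamental class of $T_c$. The exact sequence of this pair therefore gives
$$H^3_c(U)\cong\bigoplus_{c\cap U\ne\emptyset,\ \dim c\le1}V_c,\qquad V_c=H_{d-3}(T_c)\ne0,$$
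compatibly with inclusions of the sets $U$. The same holds in $X'$.

Let $c'$ be a line and $0\neq a\in V_{c'}$. Since $\varphi$ is a proper homotopy equivalence, $\varphi^*a$ has a nonzero component in some $V_c$. For each $y\in c'$ the class $a$ comes from $H^3_c(B(y,1))$. So $\varphi^*a$ comes from $H^3_c(B(\bar\varphi(y),R))$, where $R=R(L)$. Hence $c$ meets each of the balls $B(\bar\varphi(y),R)$. ∎

In what follows, $u,v,w$ denote maps of a finite rose, and brackets denote free homotopy classes. Such a class is the same as a conjugacy class of finite tuples in the fundamental group.

Let $F$ be a small family of cores of $X'$. Choose a set $A(\mathcal E,R)$ containing $\varphi^{-1}(\bigcup F)$, and let $R'$ be as in Lemma 2.3. By that lemma, any map $u$ into $X^\circ$ is homotopic in $X^\circ$ to a map $v$ missing $A(\mathcal E,R')$. Define
$$\varphi_F[u]=[\varphi\circ v],\quad\text{a homotopy class in }X'_F.$$
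This does not depend on $v$. Indeed, a homotopy between two choices is a map of a 2-complex, and Lemma 2.3 pushes it off $A(\mathcal E,R)$ without moving its ends. It does not depend on $\mathcal E$ and $R$ either, since one $v$ can serve two choices.

The operation $\varphi_F$ is compatible with passing to subfamilies of $F$. It is also *natural*: it commutes with precomposition by maps of roses, that is, with forming words in the entries of a tuple. It is unchanged if $\varphi$ is moved a bounded distance.

**Proposition 3.2.** *For any $L$ and any map $u$ of a rose into $X^\circ$ there is $r_0$ with the following property. For every $L$-quasi-isometry $\varphi$ there is a map $w$ into $B(\varphi(o),r_0)^\circ$ which represents $\varphi_F[u]$ for all finite families $F$.*

We prove this in Section 4. Here we deduce Main Theorem from it.

By Lemma 2.4(1), two maps of a rose into $X'_F$ are homotopic there as soon as they are homotopic in $X'_{F_1}$ for every finite $F_1\subset F$. (Take for $F_1$ the cores of $F$ that meet a ball containing both images.) This holds for any family $F$, including the family of all cores. Consequently, the class of $w$ in $X'^\circ$ is unique, and $w$ represents $\varphi_F[u]$ for every small $F$. We denote this class by $\varphi_\#[u]$. The operation $\varphi_\#$ is natural.

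**Lemma 3.3.** *The operations $\varphi_\#$ and $\bar\varphi_\#$ are mutually inverse.*

**Proof:** By symmetry, it suffices to show that $\bar\varphi_F\varphi_\#[u]$ is the class of $u$ in $X_F$, for each finite family $F$ in $X$.

Choose a closed small set $A'\supset\bar\varphi^{-1}(\bigcup F)$ such that $\bar\varphi_F[w]=[\bar\varphi\circ w]$ for all maps $w$ into $X'^\circ\setminus A'$. Let $F'$ be the small family of the cores contained in $A'$. A loop in the linking torus of any other core can be slid along that core to a position outside $A'$, where it is contractible in $X'\setminus A'$. So $\bar\varphi_F$ kills it.

By van Kampen's theorem, these loops normally generate the kernel of the surjection $\pi_1X'^\circ\to\pi_1X'_{F'}$. By naturality, $\bar\varphi_F[w]$ therefore depends only on the class of $w$ in $X'_{F'}$.

Now choose $v$ homotopic to $u$ and missing so large a small set that:

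- $\varphi\circ v$ misses $A'$ and represents $\varphi_{F'}[u]$;
- the geodesic homotopy from $\bar\varphi\circ\varphi\circ v$ to $v$ misses $\bigcup F$.

Let $w$ be a small perturbation of $\varphi\circ v$ with image in $X'^\circ$. It exists because the linking tori are connected. Then, in $X_F$,
$$\bar\varphi_F\varphi_\#[u]=\bar\varphi_F[w]=[\bar\varphi\circ\varphi\circ v]=[u].\qquad∎$$

For each $g\in G$ choose $g'\in G'$ so that the distances $d(g'o',\varphi(go))$ are bounded.

**Lemma 3.4.** *For each $u$, the set of classes $g'^{-1}\varphi_\#[gu]$, $g\in G$, is finite.*

**Proof:** These are the classes $(\varphi_g)_\#[u]$, where $\varphi_g=g'^{-1}\varphi g$. The maps $\varphi_g$ are equicontinuous $L$-quasi-isometries, and they send $o$ into a bounded set. By Proposition 3.2, all our classes are represented in $B^\circ$ for a single ball $B$. By Lemma 2.4(1) they are determined by their images in $X'_F$, where $F$ consists of the cores meeting $B$.

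By Lemma 3.1 and local finiteness, all the sets $\varphi_g^{-1}(B(\bigcup F,1))$ lie in one small set. So a single map $v$ serves in the definition of $(\varphi_g)_F[u]$ for all $g$, and the maps $\varphi_g\circ v$ stay at distance at least 1 from $\bigcup F$. They form a precompact family by the Arzelà–Ascoli theorem. Any two of them at distance less than 1 are homotopic in $X'_F$. ∎

*The isomorphism $\psi$.* Let $s_0$ be a tuple in $N$ with trivial centralizer in $\Gamma$, and let $s_0'$ represent $\varphi_\#[s_0]$. Suppose that $n'\in N'$ centralizes $s_0'$. By naturality and Lemma 3.3, $\bar\varphi_\#[s_0',n']=[s_0,1]$, and hence $n'=1$.

For each $n\in N$ there is thus a unique $\psi(n)\in N'$ with $\varphi_\#[s_0,n]=[s_0',\psi(n)]$. By naturality, $\psi$ is a homomorphism and $\varphi_\#[s]=[\psi(s)]$ for every tuple $s$. By Lemma 3.3 it is an isomorphism. We now enlarge $s_0$ so that $\psi(s_0)$ has trivial centralizer in $\Gamma'$.

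*The map $\Phi$.* Lemma 3.4 can be restated as follows.

(†) For each tuple $s$ in $N$ there is a finite set $T(s)$ of tuples in $N'$ such that, for each $\gamma\in\Gamma$ with image $g\in G$, some lift $\delta\in\Gamma'$ of $g'$ satisfies $\delta^{-1}\psi(\gamma s\gamma^{-1})\delta\in T(s)$.

Let $\Phi(\gamma)$ be such a $\delta$ for $s=s_0$. We make this choice for one $\gamma$ in each coset of $N$, and extend by $\Phi(n\gamma)=\psi(n)\Phi(\gamma)$. It remains to show that $\Phi$ is a quasi-isometry.

Suppose that $\delta^{-1}\psi(\gamma s_0\gamma^{-1})\delta$ lies in a given finite set. Then $\delta^{-1}\Phi(\gamma)$ conjugates a member of $T(s_0)$ with trivial centralizer into that set. So $\delta$ is close to $\Phi(\gamma)$, uniformly in $\gamma$.

For a generator $a$ of $\Gamma$, apply (†) to $s=(s_0,as_0a^{-1})$. The resulting $\delta$ is uniformly close to both $\Phi(\gamma)$ and $\Phi(\gamma a)$. Hence $\Phi$ is Lipschitz. So is the map $\bar\Phi$ built in the same way from $\bar\varphi$, $\psi^{-1}$ and $\psi(s_0)$.

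Finally, write $\psi(\gamma s_0\gamma^{-1})=\Phi(\gamma)t\Phi(\gamma)^{-1}$ with $t\in T(s_0)$. Apply (†) for $\bar\varphi$ to the tuple $(\psi(s_0),t)$ and the element $\Phi(\gamma)$, obtaining $\delta\in\Gamma$. The first part of the tuple shows that $\delta$ is uniformly close to $\bar\Phi\Phi(\gamma)$. The second shows that $\delta^{-1}\gamma s_0\gamma^{-1}\delta$ lies in a fixed finite set, so $\delta$ is uniformly close to $\gamma$. Thus $\bar\Phi\Phi$ is at bounded distance from the identity, and by symmetry so is $\Phi\bar\Phi$. Main Theorem follows. ∎

## 4. Proof of Proposition 3.2.

We first show that a map can be pushed outwards so as to avoid any one prescribed direction. Convergence below refers to the visual compactification $X\cup\partial X$. For $\xi,\zeta\in\partial X$ write $\xi\sim\zeta$ if $\xi=\zeta$, or if both lie in $\partial c$ for one large core $c$. This is an equivalence relation, because the cores are isolated.

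**Lemma 4.1.** *Let $\alpha_j$ be $\mu$-quasi-geodesics with $d(o,\alpha_j)\to\infty$, whose endpoints $x_j,y_j$ converge to $\xi,\zeta$. Then $\xi\sim\zeta$.*

**Proof:** Assume $\xi\ne\zeta$, and put $\sigma_j=[x_j,y_j]$. We pass to subsequences freely.

Suppose that $d(o,\sigma_j)\to\infty$, and apply (F3) to the triangles with vertices $o,x_j,y_j$. Beyond a fixed distance from $o$, longer and longer portions of $[o,x_j]$ and of $[o,y_j]$ are far from the other two sides. So they lie near one large core. By local finiteness we may take this core $c$ independent of $j$. Then $\xi,\zeta\in\partial c$.

Otherwise all $\sigma_j$ meet a fixed ball, and they converge to a line from $\xi$ to $\zeta$. By (F2), a point of $\sigma_j$ in this ball lies on a subsegment in $B(c,M)$ whose endpoints tend to infinity. Again the large core $c$ may be taken independent of $j$. So $\xi,\zeta\in\partial c$. ∎

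Fix a compact set $K\subset X$. For a centre $E$, let $W(E)$ be the union of all paths that start in $K$ and escape from $E$.

**Lemma 4.2.** *For each $\xi\in\partial X$ there is a centre $E$ such that $W(E)$ accumulates at no point equivalent to $\xi$.*

**Proof:** *Case 1: $\xi\in\partial c$ for a large core $c$.* Take $E=c$. Suppose that paths $\alpha_j$ escaping from $c$ join $x_j\in K$ to points $z_j$ converging into $\partial c$. A subsequence of the segments $\sigma_j=[x_j,z_j]$ converges to a ray at bounded distance from $c$. Let $M$ be given by (F2) for $\mu=\lambda$. There is $M_1\ge M$ such that, for each $t$, we have $\sigma_j[0,t]\subset B(c,M_1)$ for large $j$.

Since $\alpha_j$ escapes from $c$, there is $t_0$ such that every point of $B(c,M_1)$ which is $M$-close to $\alpha_j$ lies within $t_0$ of $x_j$. Choose $t>t_0$ so that $t-t_0$ exceeds the diameters of all sets $B(c,M_1)\cap B(c_1,M_1)$, $c_1\ne c$, and let $j$ be large.

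The point $\sigma_j(t)$ is not $M$-close to $\alpha_j$. So it lies on a subsegment $\sigma_j[a,b]\subset B(c_1,M)$ as in (F2). Since $a\le t$, we get $a\le t_0$, and then $c_1=c$ by the choice of $t$. But now also $b\le t_0<t$, a contradiction.

*Case 2: $\xi$ lies in the boundary of no large core.* The ray $[o,\xi)$ then contains points $y_i\to\xi$ at distance at least 1 from all large cores. Choose $g_i\in G$ so that the points $g_iy_i$ stay bounded. After passing to a subsequence, the rays $g_i[o,\xi)$ converge to a line $l$, with $g_io\to\zeta^-$ and $g_i\xi\to\zeta^+$, the ends of $l$.

The line $l$ lies in no large core. By Lemma 1.2 it is not parallel to one either. Hence $\zeta^-\not\sim\zeta^+$.

We claim that $E=y_i$ works for some $i$. If not, choose for each $i$ a path $\alpha_i$ which escapes from $y_i$, starts in $K$, and ends at a point $z_i$ so close to $\xi$ that $g_iz_i\to\zeta^+$. The path $\alpha_i$ stays at distance at least $d(y_i,K)-\lambda$ from $y_i$, so $d(o,g_i\alpha_i)\to\infty$. The initial points of $g_i\alpha_i$ converge to $\zeta^-$. This contradicts Lemma 4.1. ∎

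**Lemma 4.3.** *For each $\mu$ there is $\rho$ with the following property. For every $y\in X$ there is a centre $E$ such that no point of $W(E)$ is joined to $y$ by a concatenation of two $\mu$-quasi-geodesics outside $B(o,\rho)$.*

**Proof:** Otherwise, for each $\rho=j$ there is a point $y_j\notin B(o,j)$ for which every centre fails. We may assume that $y_j\to\xi\in\partial X$. Let $E$ be given by Lemma 4.2, and let $z_j\in W(E)$ be joined to $y_j$ as in the statement. Pass to a subsequence along which the $z_j$ and the concatenation points converge. Two applications of Lemma 4.1 give $\lim z_j\sim\xi$, a contradiction. ∎

We can now prove the proposition. Let $K$ be the image of $u$, and let $\lambda'$ be the constant of Lemma 2.4 for $X'$. Choose $\mu\ge1$, depending only on $L$, so that $\bar\varphi$ takes $\lambda'$-quasi-geodesics to $\mu$-quasi-geodesics, even after one endpoint is moved by $L$. Let $\rho$ be given by Lemma 4.3. Choose $r_0\ge1$, depending only on $L$ and $\rho$, so that $\bar\varphi$ maps the complement of $B_0=B(\varphi(o),r_0)$ outside $B(o,\rho+L)$.

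Let $F_0$ be the family of cores meeting $B_0$. List the other cores of $X'$ as $c_1,c_2,\dots$, so that their distances $r_i$ from $\varphi(o)$ are nondecreasing. Put $F_i=F_0\cup\{c_1,\dots,c_i\}$. By Lemma 2.4(1), the class $\varphi_{F_0}[u]$ is represented by a map $w$ into $B_0^\circ$. We show by induction that the same $w$ represents every $\varphi_{F_i}[u]$.

Assume this for $i-1$. Let $p$ be the point of $c_i$ nearest to $\varphi(o)$, and let $E$ be the centre given by Lemma 4.3 for $y=\bar\varphi(p)$. Let $u_t$ be the homotopy of Lemma 2.2 for $E$. Its image lies in $W(E)$, and the images of the maps $u_t$ leave every ball as $t\to\infty$.

For large $t$, Lemma 2.3 turns $u_t$ into a map $v$ such that $\varphi\circ v$ represents $\varphi_{F_i}[u]$. In doing so it moves points by a distance bounded independently of $t$. Fix $t$ so large that all the segments $[u_t(z),v(z)]$ miss $B(o,\rho)$.

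No point $\varphi(v(z))$ is joined to $p$ by a $\lambda'$-quasi-geodesic outside $B(\varphi(o),r_i)$. Indeed, applying $\bar\varphi$ to such a quasi-geodesic, we would get a $\mu$-quasi-geodesic from $v(z)$ to $y$ outside $B(o,\rho)$. Together with $[u_t(z),v(z)]$, this would contradict the choice of $E$.

By the inductive assumption, $\varphi\circ v$ and $w$ are homotopic in $X'_{F_{i-1}}$. By Lemma 2.4(2) they are homotopic in $X'_{F_i}$. This completes the induction. Since every finite family lies in some $F_i$, the proposition follows. ∎

## 5. Applications of Main Theorem.

*Fillings act on cored spaces.*

We first justify the examples named in the introduction. For a $2\pi$-filling in the sense of [FM], the filling cores are locally convex in a nonpositively curved space, and hence $\pi_1$-injective. So $N_b$ is exactly the group of the collapsed torus, and (R) holds.

For a sufficiently deep group theoretic filling, with nontrivial kernels $N_i$ in the cusp groups $P_i$, we have $N\cap P_i=N_i$ by [O]. The group $N$ is a free product of conjugates of the $N_i$ by [DGO]. Each $N_i$ consists of long translations, since an element with nontrivial rotational part has a short nontrivial commutator with some translation. So (R) holds again.

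**Lemma 5.1.** *Every filling $G=\Gamma/N$ acts on a cored space $X$ such that $X^\circ$ is $G$-equivariantly homeomorphic to $\mathbb H/N$. Moreover, some finite subset of $N$ has trivial centralizer in $\mathrm{Isom}(\mathbb H)$.*

**Proof:** The group $N$ is an infinite normal subgroup of a lattice, so its limit set is $\partial\mathbb H$ and its centralizer is trivial. Two loxodromic elements of $N$ with distinct axes have a compact centralizer. Descending chains of compact Lie groups terminate, so the last assertion follows. This also gives Definition 1.1(4).

In case (C), let $X$ be the universal cover of $\overline M$, with the lifts of the added tori as cores. Conditions (1)–(3) are immediate.

In case (R), each cusp of $\mathbb H/N$ has cross-section $\partial b/N_b=\mathbb R^k\times T$, where $T$ is a flat torus of injectivity radius greater than $\pi$. In Section 4 of [FM] such a cusp is closed by a doubly warped product of an interval $[0,a]$ with $\mathbb R^k$ and $T$. This product is locally $CAT(0)$, is negatively curved for $r>0$, and agrees with the hyperbolic metric near $r=a$. Near $r=0$ its metric is
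$$dr^2+\cosh^2\! r\; g_{\mathbb R^k}+\sinh^2\! r\; g_T,$$
and the set $\{r=0\}\cong\mathbb R^k$ is locally convex.

Close all the cusps in this way, using the same warping functions, and call the result $X$. The group $G$ acts on $X$ properly, cocompactly and isometrically. Since the groups $N_b$ generate $N$, the space $X$ is simply connected, and hence $CAT(0)$. Take the sets $\{r=0\}$ as cores. Conditions (1) and (3) are clear.

Forgetting the $T$ coordinate does not increase distances. So a geodesic from a core point to a nearby point lies in a slice on which this coordinate is constant. The slice is half of the smooth manifold with metric $dr^2+\cosh^2\!r\;g_{\mathbb R^k}$, in which the core is totally geodesic. Hence a geodesic that runs along a core cannot leave it, which is condition (2). ∎

*The proofs of Theorems 1–3.*

We use the theorem of Schwartz [Sch] in the following form. Let $\Gamma,\Gamma'$ be non-uniform lattices acting on rank one symmetric spaces $\mathbb H,\mathbb H'$ other than the hyperbolic plane, with base points $x,x'$. For every quasi-isometry $\Phi:\Gamma\to\Gamma'$ there is an isometry $h:\mathbb H\to\mathbb H'$ such that the distances $d(\Phi(\gamma)x',h\gamma x)$ are bounded.

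Note also that the normalizer $\Lambda$ of $N$ is discrete. Indeed, since $N$ is discrete, an element of $\Lambda$ close to the identity centralizes the finite set of Lemma 5.1. As $\Lambda$ contains the lattice $\Gamma$, the index $[\Lambda:\Gamma]$ is finite.

**Proof of Theorem 1:** A quasi-isometry of fillings gives a quasi-isometry $\varphi$ of their cored spaces. Let $\psi$ and $\Phi$ be given by Main Theorem, and $h$ by the theorem of Schwartz.

For $n\in N$, the identity $\Phi(n\gamma)=\psi(n)\Phi(\gamma)$ shows that the isometries $hn$ and $\psi(n)h$ are at bounded distance on $\Gamma x$. They therefore agree on $\partial\mathbb H$, and so they are equal. Hence $hNh^{-1}=N'$. Since $\Phi$ covers $\varphi$, the isometry $h$ induces $\varphi$.

In particular, (1) implies (2). If (2) holds, both fillings embed with finite index in $\Lambda/N$, which gives (3). Clearly (3) implies (1). ∎

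**Proof of Theorem 2:** Left multiplication defines a homomorphism from $\Lambda/N$ to the quasi-isometry group of $G$. It is onto by Theorem 1.

To see that it is injective, remove from $\mathbb H/N$ a $\Lambda$-invariant family of small cusp neighbourhoods. Up to equivariant homeomorphism, $X$ is obtained by collapsing, in each boundary component, the tori determined by the corresponding group $N_b$. So the action of $G$ on $X$ extends to a proper action of $\Lambda/N$ by homeomorphisms preserving $X^\circ$.

These homeomorphisms are quasi-isometries, and $h_\#[u]=[h\circ u]$ for $h\in\Lambda$. If $h$ acts at bounded distance from the identity, then $h_\#$ is the identity. So $h$ conjugates the finite set of Lemma 5.1 in the same way as some element of $N$ does. Hence $h\in N$, which proves (1).

For (2), we first check that an $L$-quasi-isometry $\varphi$ of $X$ at finite distance from the identity is at a distance bounded in terms of $L$. There are at least two cores $c_1,c_2$, since by Lemma 2.2 no core is cobounded. Let $u$ be a rose with two petals, essential in $X\setminus c_1$ and $X\setminus c_2$ respectively.

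For $g\in G$ we have $(\varphi g)_\#[u]=[gu]$. By Proposition 3.2 this class is represented in the contractible ball $B(\varphi(go),r_0)$, which must therefore meet both $gc_1$ and $gc_2$. Thus $g^{-1}\varphi(go)$ lies in the bounded set $B(c_1,r_0)\cap B(c_2,r_0)$, as required.

A finitely generated group $Q$ quasi-isometric to $G$ quasi-acts on $\Lambda/N$ properly and coboundedly. By (1) this gives a homomorphism $\theta:Q\to\Lambda/N$. By what we have just checked, each $q\in Q$ acts uniformly close to $\theta(q)$. Hence $\theta$ has finite kernel and finite index image. ∎

**Proof of Theorem 3:** Let $\Gamma/N_i$ be pairwise quasi-isometric fillings. By Theorem 1 the groups $N_i$ are conjugate in $\mathrm{Isom}(\mathbb H)$. Their normalizers $\Lambda_i$ are lattices containing $\Gamma$, and there are only finitely many such lattices [W]. If $\Lambda_i=\Lambda_j$, then an isometry conjugating $N_i$ to $N_j$ normalizes $\Lambda_i$. Since $\Lambda_i$ has finite index in its normalizer, only finitely many groups $N_j$ occur.

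For the second assertion, let $M=\mathbb H/\Gamma$ be a finite volume hyperbolic $(n+1)$-manifold with toral cusps. By residual finiteness, it has finite regular covers $M_j$ in which the systoles of the cusp tori tend to infinity. Let $N_j$ be generated by the parabolic elements of $\pi_1M_j$. For large $j$, the Mosher–Sageev group $\pi_1M_j/N_j$ has finite index in the filling $\Gamma/N_j$, and its boundary is $\mathcal X(T^n)$ by Theorem 3 of [Sw]. Infinitely many of the $N_j$ are distinct, so the first assertion completes the proof. ∎
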